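\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\bn}{\mathbf n}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}

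\title{Finite-Dimensional K-Operators for Diagonal Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify finite-dimensional irreducible representations of the coideal subalgebras of quantum affine algebras that govern diagonal integrable boundaries. Such algebras exist for every simple Lie algebra $\g$ and every symmetric subalgebra $\fk$ of maximal rank, the first example being the augmented $q$-Onsager algebra. In all Lie types, the irreducible modules with integral weights are parametrized by a Weyl chamber of $\g$ lying in the dominant chamber of $\fk$, together with an arbitrary tuple of monic polynomials. Each of them occurs in an open spin chain. We also classify the spinorial modules in the orthogonal types. The classification is thus complete for all classical $\g$ and for all Hermitian pairs. The same proof applies to twisted Yangians of inner type.
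\end{abstract}

\section{Introduction}

\subsection{Background}
An integrable boundary of a quantum spin chain is encoded in a solution of the reflection equation~\cite{Sk}
\[
R_{12}(u/v)\,\mathcal K_1(u)\,R_{21}(uv)\,\mathcal K_2(v)=\mathcal K_2(v)\,R_{12}(uv)\,\mathcal K_1(u)\,R_{21}(u/v).
\]
One speaks of a K-operator when the entries of $\mathcal K(u)$ lie in an algebra $B$. Lemarthe, Baseilhac and Gainutdinov~\cite{LBG} constructed K-operators of all spins for a central extension of the $q$-Onsager algebra, and formulated axioms for a universal K-matrix from which they should descend. For the coideal subalgebras $B$ of quantum affine symmetric pairs~\cite{Ko}, a universal K-matrix was obtained by Appel and Vlaar~\cite{AV25}.

Every finite-dimensional $B$-module $M$ turns the K-operator into a matrix solution, describing a boundary with space of internal states $M$. The basic examples are the open spin chains, that is, tensor products of modules over the quantum loop algebra restricted to $B$. On these the K-operator becomes Sklyanin's dressed K-matrix. Two questions arise. What are the irreducible finite-dimensional $B$-modules? Do they all occur in spin chains? Without a boundary, both are answered in all Lie types by Drinfeld polynomials~\cite{Dr,CP95}.

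\subsection{Representations of boundary algebras}
With a boundary, answers are known only for particular families. In the trigonometric case, Ito and Terwilliger~\cite{IT} treated the augmented $q$-Onsager algebra, and through it the $q$-Onsager algebra itself. Gow and Molev~\cite{GM} treated the symplectic twisted $q$-Yangian. In the rational case, the pairs of type A are due to Molev~\cite{Mo} and to Molev and Ragoucy~\cite{MR}. Guay, Regelskis and Wendlandt~\cite{GRW1,GRW2} solved the Hermitian and the trivial pairs of types B, C, D, and the pair $(\so_{2n+1},\so_{2n})$. For the other orthogonal and symplectic pairs they found necessary conditions. Recent work has focused on presentations, K-matrices and $q$-characters, see for instance~\cite{ALPV,BG}. To our knowledge, there is no classification for any pair of exceptional type, nor for trigonometric diagonal boundaries in types B, C, D.

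The classifications above use highest weights for one fixed Borel subalgebra. The difficulty is that the simple roots of the symmetric subalgebra $\fk$ need not be simple for $\g$. Finite-dimensionality then imposes conditions that are not visible in rank one.

\subsection{Goal and main results}
We consider the quantum symmetric pairs of untwisted affine type whose coideal subalgebra contains a torus of full rank, so that their K-matrices preserve weights. We call them \emph{diagonal}. They are attached to the pairs $(\g,\fk)$, where $\fk$ is the fixed subalgebra of an inner automorphism $\sigma$ with $\sigma^2=1$. For $\g=\mathfrak{sl}_2$ and $\sigma\ne1$, one finds the augmented $q$-Onsager algebra of the XXZ chain with diagonal boundary fields~\cite{BB,LBG}.

A Weyl chamber of $\g$ is \emph{admissible} if it lies in the dominant chamber of $\fk$. There are $[W:W_\fk]$ of these: for instance $\binom np$ for $(\mathfrak{sl}_n,\mathfrak s(\mathfrak{gl}_p\oplus\mathfrak{gl}_{n-p}))$, and $135$ for $(E_8,D_8)$. A simple $B$-module is \emph{integral} if its weights lie in the weight lattice of $\g$, and \emph{spinorial} otherwise. The standard normalization of weights is explained in Section~\ref{sec:weights}.

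\begin{thm}\label{main}
Let $B$ be a diagonal coideal subalgebra for a simple Lie algebra $\g$ of rank~$r$.
\begin{enumerate}
\item[(i)] The finite-dimensional simple integral $B$-modules are in bijection with the tuples
\[
(C;P_1,\dots,P_r),
\]
where $C$ is an admissible chamber and $P_1,\dots,P_r\in\CC[x]$ are arbitrary monic polynomials.
\item[(ii)] Each of them is a composition factor of a tensor product of fundamental modules of the quantum loop algebra.
\item[(iii)] For $(\g,\fk)=(\so_N,\so_{2p}\oplus\so_{N-2p})$ with $2p\ge4$ and $N-2p\ge3$, the simple spinorial modules are in bijection with a second copy of the same set.
\end{enumerate}
\end{thm}

The bijection is described in Theorem~\ref{class}, and the version for twisted Yangians is Theorem~\ref{yang}. Apart from the pairs in~(iii), spinorial modules can exist only for
\begin{equation}\label{seven}
\begin{gathered}
(E_6,A_5A_1),\quad (E_7,A_7),\quad (E_7,D_6A_1),\quad (E_8,D_8),\\
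(E_8,E_7A_1),\quad (F_4,C_3A_1),\quad (G_2,A_1A_1).
\end{gathered}
\end{equation}
For these seven pairs we reduce the spinorial case to the existence of finitely many modules, which we do not prove. For every other diagonal pair the classification is complete. Non-diagonal boundaries are not treated here.

The idea is to let the module choose its chamber. We select the weight farthest from a generic point close to the origin, and work in the chamber adapted to this weight. Rank-one estimates then bound the algebra that acts on the weight space, and spin chains show that the bound is attained. The chains are built on one boundary module for each chamber. These modules are obtained by fusion at special spectral parameters, and their weights are controlled by Demazure modules.

Several ingredients have earlier origins. The algebra acting on a highest weight space comes from the theory of Weyl modules~\cite{CP01,CFK}. Its classical version for the present pairs, in one fixed chamber, was studied in~\cite{CKO}. Ordering weights by their length goes back to Vogan's lowest $K$-types~\cite{Vo}, and a related order is used for Iwahori algebras in~\cite{FKMO}. The weights of our integral boundary modules are those of Steinberg's basis~\cite{St}.

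Section~\ref{sec2} introduces the algebras and the notion of top weight. In Section~\ref{sec3} we compare $B$ with a twisted current algebra, and determine the algebra acting on the top of a spin chain. Boundary modules are constructed in Section~\ref{sec4}, and the classification follows in Section~\ref{sec5}. Open problems are collected in Section~\ref{sec6}. The estimate on the weights of boundary modules is proved in Appendix~\ref{app}.

\medskip
\noindent{\bf Notations.} The ground field is $\CC$, the number $q\in\CC$ is transcendental, and $\NN=\{0,1,2,\dots\}$. We write $\h$, $W$, $\sP$, $\sQ$ for the Cartan subalgebra, the Weyl group, and the weight and root lattices of $\g$. Short roots have $(\alpha,\alpha)=2$, and $e_\alpha$, $f_\alpha$ are root vectors of weights $\pm\alpha$. The set of weights of a module $M$ is $\wt M$. Finally, $\mathbb A\subset\CC$ is the local ring of $\mathbb Q[q^{1/2}]$ at $q^{1/2}=1$.

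\section{Diagonal quantum symmetric pairs}\label{sec2}
We first recall the symmetric pairs and their coideal subalgebras. Then we attach a weight and a chamber to every finite-dimensional module.

\subsection{The symmetric pair and its current algebra}
Let $\alpha_i$, $i\in I=\{0,\dots,r\}$, be the simple roots of the untwisted affine algebra $\widehat\g$. Let $(a_{ij})$ be its Cartan matrix and $\delta=\sum a_i\alpha_i$ the null root. The image in $\sQ$ of an element $\beta$ of the affine root lattice is denoted by $\bar\beta$. Choose $X\subset I$ such that $I\setminus X$ consists of
\begin{center}
(a) one node with $a_i=1$,\qquad (b) one node with $a_i=2$,\qquad or (c) two nodes with $a_i=1$.
\end{center}
Define an additive function $\deg$ by $\deg\alpha_j=0$ for $j\in X$. For $i\notin X$, put $\deg\alpha_i=2$ in case~(a) and $\deg\alpha_i=1$ in cases (b), (c). Then $\deg\delta=2$.

A root $\bar\beta$ of $\g$ is \emph{compact} if $\deg\beta$ is even, and \emph{noncompact} otherwise. This parity defines an inner automorphism $\sigma$ and a decomposition $\g=\fk\oplus\mathfrak m$. The roots of $\fk\supset\h$ are the compact roots, and its simple roots are the $\bar\alpha_j$, $j\in X$. All inner involutions arise in this way~\cite[Chapter~8]{Kac}. Case~(a) is $\fk=\g$, and case~(c) is the Hermitian one.

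The twisted current algebra
\[
\fp=\fk\otimes\CC[t^2]\ \oplus\ \mathfrak m\otimes t\,\CC[t^2]
\]
is graded by $\sQ$ and by the degree in $t$. It is isomorphic to the parabolic subalgebra of the loop algebra generated by $\h$, the Chevalley generators $e_j$ with $j\in X$, and all $f_i$. Here $f_i$ has $t$-degree $\deg\alpha_i$. The Chevalley--Serre relations among these generators present $\fp$, see~\cite[Theorem~9.11]{Kac}.

\subsection{The coideal subalgebra}
Let $U_q\widehat\g$ have generators $E_i$, $F_i$, $K_\beta$, with $K_i=K_{\alpha_i}$ and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
Let $U_X$ be the subalgebra of the nodes in $X$, and let $w_X$ be the longest element of $W_\fk$.

The involution $\theta\beta=\beta-(\deg\beta)\delta$ permutes the affine roots and reverses their degrees. Hence $-w_X\theta$ is a diagram involution $\tau$. The pair $(X,\tau)$ is admissible in the sense of~\cite{Ko}: the parity condition required there holds because the Coxeter number is even in case~(b). For $i\notin X$, let $Z_i$ be a highest weight vector of the simple $U_X$-module $\operatorname{ad}(U_X)E_{\tau i}$. Its weight is $-\theta\alpha_i$.

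\begin{defn}
Fix $c_i\in\CC^*$ for $i\notin X$. The \emph{diagonal coideal subalgebra} $B$ is generated by $U_X$, the $K_\beta$ with $\deg\beta=0$, and the elements
\[
b_i=F_i+c_iZ_iK_i^{-1},\qquad i\notin X .
\]
\end{defn}

Both terms of $b_i$ have weight $-\bar\alpha_i$ modulo $\delta$. Therefore $B=\bigoplus_{\gamma\in\sQ}B[\gamma]$ is graded by $\sQ$. Give $b_i$ the degree $\deg\alpha_i$ and the other generators degree $0$. Let $B_{\le d}$ be the span of the monomials of degree at most $d$. Let $U_q\fp$ be the graded algebra generated by $U_X$, the same $K_\beta$, and all $F_i$. We use the following results of Kolb.

\begin{prop}[{\cite[Propositions~5.2 and~6.2, Theorem~7.1]{Ko}}]\label{kolb}\leavevmode
\begin{enumerate}
\item[(i)] $B$ is a right coideal, and
\begin{equation}\label{cop}
\Delta(b_i)=b_i\otimes K_i^{-1}+1\otimes F_i+c_i\big(\Delta(Z_i)-Z_i\otimes1\big)\big(K_i^{-1}\otimes K_i^{-1}\big).
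\end{equation}
In the last term, the first legs lie in $B_{\le0}$ and the second legs have degree $\deg\alpha_i$.
\item[(ii)] The assignment $F_i\mapsto b_i$ induces an isomorphism $U_q\fp\cong\gr B$.
\item[(iii)] $B$ is presented by the relations of $B_{\le0}$, the weight relations of the $b_i$, the relations $[E_j,b_i]=0$ for $j\in X$, and deformed $q$-Serre relations. There is one of the latter for each ordered pair $k\neq l$ not contained in $X$, and it is homogeneous of weight $-(1-a_{kl})\bar\alpha_k-\bar\alpha_l\ne0$.
\end{enumerate}
\end{prop}

\subsection{Weights and chambers}\label{sec:weights}
Let $\Lambda$ be the weight lattice of $\fk$ in case~(b), and let $\Lambda=\sP$ in cases (a) and~(c). Then $[\Lambda:\sP]=2$ if we are in case~(b) with $\alpha_i$ long, and $\Lambda=\sP$ otherwise. By a \emph{module} we mean a $B$-module $M=\bigoplus_{\mu\in\Lambda}M_\mu$ such that $K_\beta$ acts on $M_\mu$ as $q^{(\bar\beta,\mu)}$.

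\begin{rem}\label{twist}
This is the usual restriction to type one, and it loses nothing. On any finite-dimensional simple $B$-module, $K_\beta$ is diagonalizable with eigenvalues $\chi(\beta)q^{(\bar\beta,\mu)}$, $\mu\in\Lambda$. Here $\chi$ is a fixed character with $\chi(\alpha_j)=\pm1$ for $j\in X$. By Proposition~\ref{kolb}(iii), $\chi$ extends to a character of $B$ killing $E_j$, $F_j$ and $b_i$. By~\eqref{cop}, the map $(\chi\otimes\mathrm{id})\Delta$ is an isomorphism onto the diagonal coideal subalgebra with rescaled parameters $c_i$. It removes~$\chi$.
\end{rem}

For an admissible chamber $C$, let $\gamma_1,\dots,\gamma_r$ be its simple roots and $\omega_1,\dots,\omega_r$ its fundamental weights. They are numbered so that $\omega_j$ is $W$-conjugate to the $j$th fundamental weight of $\g$. Whenever $C$ is fixed, positivity of roots refers to $C$. The positive compact roots do not depend on~$C$.

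Fix a real weight $\epsilon$ satisfying the following three conditions:
\begin{itemize}
\item $(\epsilon,\bar\alpha_j)>0$ for $j\in X$;
\item $|\pair\epsilon\alpha|<\frac12$ for all roots $\alpha$;
\item $(\epsilon,\mu)\notin\mathbb Q$ for all nonzero $\mu\in\Lambda$.
\end{itemize}
Then the function $\mu\mapsto|\mu+\epsilon|$ is injective on $\Lambda$.

\begin{defn}
The \emph{top weight} of a nonzero finite-dimensional module $M$ is the element $\lambda\in\wt M$ for which $|\lambda+\epsilon|$ is maximal.
\end{defn}

Since $\wt M$ is $W_\fk$-invariant, the top weight is dominant for $\fk$. Hence $\lambda+\epsilon$ lies in a unique admissible chamber $C$. For $\xi\in\Lambda/\sP$, let $\lambda_{C,\xi}$ be the unique element of $\xi$ with $0<\pair{\lambda_{C,\xi}+\epsilon}{\gamma_j}<1$ for all $j$. Then every top weight is uniquely of the form
\begin{equation}\label{top}
\lambda=\lambda_{C,\xi}+\sum_jn_j\omega_j,\qquad n_j=\lfloor\pair{\lambda+\epsilon}{\gamma_j}\rfloor\in\NN .
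\end{equation}
For the trivial coset we obtain the Steinberg weight
\begin{equation}\label{stein}
\lambda_C=\sum_{j:\ (\epsilon,\gamma_j)<0}\omega_j .
\end{equation}
Only noncompact roots $\gamma_j$ contribute to this sum.

\section{Universal modules and spin chains}\label{sec3}
In this section an admissible chamber $C$ is fixed. We bound the algebra acting on a highest weight space from above, by passing to $\fp$. We then bound it from below by means of spin chains. The two bounds agree, see Proposition~\ref{iso}.

\subsection{The upper bound}
Let $\lambda\in\Lambda$, and let $S\subset\lambda+\sQ$ be a finite set containing $\lambda$. Let $\cM(\lambda,S)$ be the module generated by a vector $v$ of weight $\lambda$, with the relations $B[\gamma]v=0$ for $\lambda+\gamma\notin S$. It is filtered by the spaces $B_{\le d}v$. Its weight space
\[
A(\lambda,S)=\cM(\lambda,S)_\lambda
\]
is a quotient algebra of $B[0]$. It acts on $M_\lambda$ for every module $M$ with $\wt M\subset S$. Define the graded $\fp$-module $\bM(\lambda,S)$ in the same way, with $U(\fp)$ in place of $B$.

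\begin{lem}\label{semi}
For all $\nu$ and $d$, we have $\dim\cM(\lambda,S)_{\nu,\le d}\le\dim\bM(\lambda,S)_{\nu,\le d}$.
\end{lem}
\begin{proof}
By Proposition~\ref{kolb}(ii), $\gr\cM(\lambda,S)$ is a quotient of the module $\cM'$ defined in the same way for $U_q\fp$. On weight modules, the relations of $U_q\fp$ are the $q$-Serre relations together with $[E_j,F_i]=\delta_{ij}[\pair\nu{\bar\alpha_j}]_{q_j}$ in weight $\nu$. Their coefficients lie in $\mathbb A$. So the same presentation defines an $\mathbb A$-form of $\cM'$, whose reduction at $q=1$ is a rational form of $\bM(\lambda,S)$.

This form is spanned by the vectors $fev$, where $f$ is a word in the $F_i$ and $e$ is a word in the $E_j$. As $S$ is finite, only finitely many such vectors of given weight and degree are nonzero. The claim follows from Nakayama's lemma.
\end{proof}

For $\bn\in\NN^r$, we say that $S$ is \emph{$\bn$-bounded at $\lambda$} if
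\[
\lambda+\alpha\notin S\ \text{ for all positive roots }\alpha,\qquad\lambda-m\gamma_j\notin S\ \text{ for all $j$ and all }m>n_j .
\]
Consider the ring of multisymmetric polynomials
\[
\mathcal S_\bn=\bigotimes_{j=1}^r\CC[x_{j,1},\dots,x_{j,n_j}]^{\mathfrak S_{n_j}},\qquad\deg x_{j,m}=2 .
\]
Let $H_\bn(d)$ be the dimension of its part of degree at most $d$. We write $\mathbf 1_j$ for the $j$th unit vector of $\NN^r$.

\begin{lem}\label{upper}
Let $S$ be $\bn$-bounded at $\lambda$.
\begin{enumerate}
\item[(i)] We have $\dim A(\lambda,S)_{\le d}\le H_\bn(d)$.
\item[(ii)] If $\bn=\mathbf 1_j$ and $\gamma_j$ is noncompact, then $\dim\cM(\lambda,S)_{\lambda-\gamma_j,\le d}\le H_\bn(d-1)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{semi} we may work in $\bM(\lambda,S)$. The positive root spaces of $\fp$ kill $v$. By the PBW theorem, $\bM(\lambda,S)_\lambda$ is a quotient of the symmetric algebra of $\h\otimes t^2\CC[t^2]$. That algebra is freely generated by the elements $\Gamma_{j,m}$, $m\ge1$, of degree $2m$, defined by
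\[
\sum_{m\ge0}\Gamma_{j,m}s^m=\exp\Big(-\sum_{k\ge1}(\gamma_j^\vee\otimes t^{2k})\,\frac{s^k}{k}\Big).
\]
Put $e=e_{\gamma_j}t^2$, $f=f_{\gamma_j}$ if $\gamma_j$ is compact, and $e=e_{\gamma_j}t$, $f=f_{\gamma_j}t$ otherwise. The Lie algebras generated by $e,f$ in the two cases are isomorphic, by a map fixing the elements $\gamma_j^\vee\otimes t^{2k}$. Garland's identity~\cite{Ga}, in the form of~\cite[Lemma~1.3]{CP01}, therefore gives
\[
e^mf^mv=(-1)^m(m!)^2\,\Gamma_{j,m}v
\]
in both cases. Hence $\Gamma_{j,m}v=0$ for $m>n_j$. This proves (i), since $\mathcal S_\bn$ is also freely generated in the degrees $2m$, $1\le m\le n_j$.

In (ii), the weight space is spanned by the vectors $(f_{\gamma_j}t^{2m+1})v'$ with $v'\in\bM(\lambda,S)_\lambda$. For $m\ge1$, applying $e_{\gamma_j}t^{2m-1}$ to $f^2v'=0$ gives
\[
(f_{\gamma_j}t^{2m+1})v'=f\,(\gamma_j^\vee\otimes t^{2m})v'.
\]
So the weight space equals $f\,\bM(\lambda,S)_\lambda$, and (ii) follows from (i).
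\end{proof}

\subsection{Spin chains over a boundary module}
Let $V_j$ be the $j$th fundamental module of the quantum loop algebra. Its weights lie in $\conv(W\omega_j)$, and those in $W\omega_j$ have multiplicity one. It has an $\mathbb A$-form stable under all $E_i$ and $F_i$, see~\cite{Kas}. Let $V_j(u)$ be its twist by $E_i\mapsto u^{\deg\alpha_i}E_i$, $F_i\mapsto u^{-\deg\alpha_i}F_i$.

\begin{defn}\label{bdry}
A \emph{$(C,\mu)$-module} is a finite-dimensional module $L$ generated by a one-dimensional weight space $L_\mu$, such that
\[
\wt L\subset\mu-\sum_j\NN\gamma_j,\qquad \mu-m\gamma_j\notin\wt L\quad\text{for all $j$ and all }m\ge1 .
\]
\end{defn}

For such a module and for $\bn\in\NN^r$, consider the chain
\begin{equation}\label{chain}
M=L\otimes\bigotimes_{j=1}^r\bigotimes_{m=1}^{n_j}V_j(u_{j,m}),\qquad\lambda=\mu+\sum_jn_j\omega_j .
\end{equation}
The set $\wt M$ is $\bn$-bounded at $\lambda$. The space $M_\lambda$ is spanned by a pure tensor $w$. We regard the $u_{j,m}$ as indeterminates until they are specialized.

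\begin{lem}\label{lower}
The vectors of $B_{\le d}w$ involve only monomials $\prod u_{j,m}^{e_{j,m}}$ with $\sum|e_{j,m}|\le d$. Moreover:
\begin{enumerate}
\item[(i)] The components of total degree $-d$ of the vectors of $B_{\le d}[0]w$ span a space of dimension at least $H_\bn(d)-H_\bn(d-1)$.
\item[(ii)] If $\bn=\mathbf 1_j$, each of $u^{-2}$ and $u^2$ occurs in some vector of $B_{\le2}[0]w$. If in addition $\gamma_j$ is noncompact, each of $u^{-1}$ and $u$ occurs in some vector of $B_{\le1}[-\gamma_j]w$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from~\eqref{cop}. Let $L^0$ be the space $L$ with its action of $B_{\le0}$, on which $F_i$, $i\notin X$, acts as zero. By~\eqref{cop}, the component of degree $-d$ of a monomial of degree $d$ is the action of the corresponding monomial of $U_q\fp$ on the chain with $L^0$ in place of $L$.

Choose $\mathbb A$-forms of the $V_j$ and of the $U_X$-module $L^0$. Vectors that are independent at $q=1$ are independent, so it suffices to compute at $q=1$. There the elements of $\fp$ of positive degree kill $L^0$. The simple subquotient of $V_j$ containing the fundamental weight $\omega_j$ is an evaluation module of the loop algebra. Hence, for $h\in\h$ and $k\ge1$,
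\[
(h\otimes t^{2k})w=\sum_{j,m}\omega_j(h)\,\big(\kappa_ju_{j,m}^{-2}\big)^k\,w
\]
with constants $\kappa_j\ne0$. These power sums generate all multisymmetric polynomials in the $u_{j,m}^{-2}$, which proves (i). If $\gamma_j$ is noncompact, then $f_{\gamma_j}t$ does not kill the vector of weight $\omega_j$ in $V_j$. This gives the negative powers in (ii).

For the positive powers, let the $E_i$, $i\notin X$, act as zero on $L^0$. By~\eqref{cop}, the component of $b_i$ of highest degree is then the action of $c_iZ_iK_i^{-1}$. Since $E_{\tau i}\in\operatorname{ad}(U_X)Z_i$, the components of degree $d$ of $B_{\le d}w$ span the image of $w$ under the degree $d$ part of the opposite parabolic subalgebra. The same computation applies, with $t^{-1}$ in place of $t$.
\end{proof}

\subsection{The algebra acting on the top of a chain}
\begin{prop}\label{iso}
Let $L$ be a $(C,\mu)$-module. There are constants $\zeta_1,\dots,\zeta_r\in\CC^*$ with the following property. Let $M$ be a chain~\eqref{chain}, and let $S\supset\wt M$ be $\bn$-bounded at $\lambda$. Then the action on $M_\lambda$ is an isomorphism of filtered algebras
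\[
\phi\colon A(\lambda,S)\to\mathcal S_\bn,\qquad\text{where}\quad x_{j,m}=u_{j,m}^{-2}+\zeta_ju_{j,m}^2 .
\]
\end{prop}
\begin{proof}
Write $A=A(\lambda,S)$. Lemmas~\ref{upper}(i) and~\ref{lower}(i) give
\[
H_\bn(d)\le\dim\phi(A_{\le d})\le\dim A_{\le d}\le H_\bn(d).
\]
So $\phi$ is injective and all these numbers are equal. Only even powers of the $u_{j,m}$ occur in the image, because an affine weight $\beta$ with $\bar\beta=0$ has even degree.

First let $\bn=\mathbf 1_j$. The space $\phi(A_{\le2})$ is two-dimensional and contains $1$. By Lemma~\ref{lower}(ii), it is spanned by $1$ and $x=u^{-2}+\zeta_ju^2$ for some $\zeta_j\ne0$. Counting dimensions gives $\phi(A)=\CC[x]$.

A simple module with nonzero weight space of weight $\lambda$ is determined by this space, viewed as a $B[0]$-module. Indeed, the graph of an isomorphism between two such spaces generates the graph of an isomorphism between the modules. It follows that the composition factor of $L\otimes V_j(u)$ of highest weight depends on $u$ only through $x$.

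Now let $\bn$ be arbitrary. The character of $B[0]$ on the line $M_\lambda$ depends only on the composition factors of $M$. The Grothendieck ring of the quantum loop algebra is commutative~\cite{FR}, so this character does not change when the factors $V_j(u_{j,m})$ are permuted. Move any one of them next to $L$. By the previous paragraph, the character depends on $u_{j,m}$ only through $x_{j,m}$. Hence $\phi(A)\subset\mathcal S_\bn$. By Lemma~\ref{lower}, $\phi(A_{\le d})$ lies in degrees at most $d$. The dimensions agree, so $\phi$ is onto.
\end{proof}

\section{Boundary modules}\label{sec4}
We now construct $(C,\mu)$-modules by fusion, and then bound their weights.

\subsection{Fusion along a noncompact root}
\begin{prop}\label{fuse}
Let $L$ be a $(C,\mu)$-module and let $\gamma_j$ be noncompact. For some $u_0\in\CC^*$, the module $L\otimes V_j(u_0)$ contains a $(C,\mu+\omega_j)$-module.
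\end{prop}
\begin{proof}
Put $M=L\otimes V_j(u)$, $\lambda=\mu+\omega_j$ and $S=\wt M$. The only weight of $M$ of the form $\lambda-m\gamma_k$ with $m\ge1$ is $\lambda-\gamma_j$. Its weight space is a line, spanned by a vector $w'$.

By Lemma~\ref{upper}(ii), the part of $\cM(\lambda,S)_{\lambda-\gamma_j}$ of degree at most $1$ is spanned by a single vector $bv$ with $b\in B_{\le1}[-\gamma_j]$. Write $bw=p(u)w'$. By Lemma~\ref{lower}(ii), both $u^{-1}$ and $u$ occur in $p$. So $p$ has a zero $u_0\in\CC^*$.

Choose $y\in B_{\le2}[0]$ with $yw=xw$, as in Proposition~\ref{iso}. The vector $by^mv$ has degree at most $2m+1$, and its image in $M$ is $p(u)x^mw'$. These images are linearly independent. By Lemma~\ref{upper}(ii), the vectors $by^mv$ span $\cM(\lambda,S)_{\lambda-\gamma_j}$. Hence $B[-\gamma_j]w=0$ at $u=u_0$, and $Bw$ is the required module.
\end{proof}

The trivial module is a $(C,0)$-module for every $C$. In view of~\eqref{stein}, we obtain the following.

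\begin{cor}\label{exist}
For every admissible chamber $C$ there is a $(C,\lambda_C)$-module $L_C$, which is a submodule of a tensor product of fundamental modules.
\end{cor}

\subsection{Weights of boundary modules}
Definition~\ref{bdry} restricts the weights of $L$ only as seen from the chamber $C$. The next result bounds them in all directions.

\begin{prop}\label{hull}
Let $L$ be a $(C,\mu)$-module with $\mu+\epsilon\in C$. Then
\[
\wt L+\epsilon\ \subset\ \conv W(\mu+\epsilon).
\]
\end{prop}

By Lemma~\ref{semi}, it suffices to prove the same inclusion for the $\fp$-module $\bM(\mu,\wt L)$. This is done in Appendix~\ref{app}.

\section{The classification}\label{sec5}
We combine the previous two sections to prove Theorem~\ref{main}, and then pass to the rational case.

\subsection{Simple modules with a given top weight}
\begin{thm}\label{class}
Let $C$ be admissible, let $\xi\in\Lambda/\sP$, and let $L$ be a $(C,\lambda_{C,\xi})$-module. Fix $\bn\in\NN^r$ and define $\lambda$ by~\eqref{top}. The finite-dimensional simple modules with top weight $\lambda$ are in bijection with the tuples $(P_1,\dots,P_r)$ of monic polynomials with $\deg P_j=n_j$.

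The module attached to the polynomials
\[
P_j(x)=\prod_{m=1}^{n_j}\big(x-u_{j,m}^{-2}-\zeta_ju_{j,m}^2\big)
\]
is the unique composition factor of the chain~\eqref{chain} having the weight $\lambda$. Its top weight space is one-dimensional.
\end{thm}
\begin{proof}
Put
\[
S=\{\nu\in\lambda+\sQ:\ |\nu+\epsilon|\le|\lambda+\epsilon|\}.
\]
Since $\lambda+\epsilon\in C$, we have $\lambda+\alpha\notin S$ for positive $\alpha$. For $m\ge1$, the weight $\lambda-m\gamma_j$ lies in $S$ exactly when $m\le\pair{\lambda+\epsilon}{\gamma_j}$. Thus $S$ is $\bn$-bounded at $\lambda$.

For $\nu_1,\nu_2$ in the closure of $C$, one has $\conv W\nu_1+\conv W\nu_2=\conv W(\nu_1+\nu_2)$. So Proposition~\ref{hull} shows that the chain $M$ satisfies $\wt M+\epsilon\subset\conv W(\lambda+\epsilon)$. In particular $\wt M\subset S$. By Proposition~\ref{iso}, we get $A(\lambda,S)\cong\mathcal S_\bn$.

Let $N$ be simple with top weight $\lambda$. Then $\wt N\subset S$, so $N_\lambda$ is a simple $\mathcal S_\bn$-module. It is therefore one-dimensional and given by a tuple of monic polynomials. As noted in the proof of Proposition~\ref{iso}, it determines $N$.

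Conversely, the map $u\mapsto u^{-2}+\zeta_ju^2$ from $\CC^*$ to $\CC$ is surjective. So every tuple is realized on $M_\lambda$ for suitable $u_{j,m}\in\CC^*$. The composition factor containing this line has top weight $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i), (ii)]
The top weight of a simple integral module determines $C$ and $\bn$ by~\eqref{top}. Apply Theorem~\ref{class} with the module $L_C$ of Corollary~\ref{exist}.
\end{proof}

\begin{cor}
Choose one chain~\eqref{chain} over $L_C$ for each tuple $(C;P_1,\dots,P_r)$. The classes of these chains form a basis of the Grothendieck group of finite-dimensional modules with weights in $\sP$.
\end{cor}
\begin{proof}
Each chain contains its simple module once. Its other composition factors have top weights with smaller $|\nu+\epsilon|$, and there are only finitely many such weights. So the transition matrix is unitriangular.
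\end{proof}

\begin{ex}
For the augmented $q$-Onsager algebra there are two admissible chambers, and both modules $L_C$ are one-dimensional. We obtain another parametrization of the modules of~\cite{IT}.

For $\g=\mathfrak{sl}_3$ and $X=\{1\}$, take $\epsilon$ with decreasing coordinates. There are three admissible chambers. Their Steinberg weights are $0$, $-\varepsilon_2$ and $\varepsilon_3$, and the modules $L_C$ have dimensions $1$, $2$ and $1$.
\end{ex}

\subsection{Spinorial modules in the orthogonal types}
Let $(\g,\fk)$ be as in Theorem~\ref{main}(iii), and let $\xi$ be the nontrivial coset. In the standard coordinates, the two factors of $\fk$ correspond to $\varepsilon_1,\dots,\varepsilon_p$ and to $\varepsilon_{p+1},\dots,\varepsilon_r$. The node outside $X$ has $\bar\alpha_i=\varepsilon_p-\varepsilon_{p+1}$. In view of Theorem~\ref{class}, the next proposition completes the proof of Theorem~\ref{main}.

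\begin{prop}\label{spin}
For every admissible chamber $C$ there is a $(C,\lambda_{C,\xi})$-module.
\end{prop}
\begin{proof}
On $C$, the absolute values of the coordinates are ordered. Every coordinate $\varepsilon_a$ other than the smallest one has a constant sign $s_a$. Let $\fk'$ be the factor of $\fk$ that does not contain the smallest coordinate. Put $\mu=\frac12\sum s_a\varepsilon_a$, summed over the coordinates of $\fk'$.

Let $L$ be the simple $U_X$-module of highest weight $\mu$. It is a spin or half-spin module for $\fk'$, and it is trivial for the other factor. Let $b_i$ act on $L$ as zero. Each weight $(1-a_{kl})\bar\alpha_k+\bar\alpha_l$ with $i\in\{k,l\}$ has a nonzero projection to both factors, so it is not a difference of weights of $L$. By Proposition~\ref{kolb}(iii), $L$ is a $B$-module.

We have $\pair\mu{\gamma_j}=0$ for every compact $\gamma_j$. Every noncompact $\gamma_j$ has a nonzero projection to the other factor. Hence $L$ is a $(C,\mu)$-module.

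It remains to compare $\mu$ with $\lambda_{C,\xi}$. For compact $\gamma_j$, both pair to $0$ with $\gamma_j^\vee$. For long noncompact $\gamma_j$, the pairings are $\pm\frac12$ and $\frac12$, respectively. For short noncompact $\gamma_j$, the first is $0$ and the second is $0$ or $1$. So $\lambda_{C,\xi}-\mu$ is a sum of weights $\omega_j$ with $\gamma_j$ noncompact, and Proposition~\ref{fuse} applies.
\end{proof}

\subsection{Twisted Yangians}
Filter the Yangian $Y\g$ so that $\gr Y\g=U(\g[t])$. By a \emph{twisted Yangian} for $\sigma$ we mean a right coideal subalgebra $B\subset Y\g$ that contains $\fk$ and satisfies $\gr B=U(\fp)$. Up to exchanging left and right, the standard twisted Yangians inside $Y\g$ are of this kind, see~\cite{MR,GR} for the classical types and~\cite{BR} for a uniform construction. Weights now refer to $\h\subset B$, and $V_j(u)$ is a fundamental $Y\g$-module shifted by $u\in\CC$.

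\begin{thm}\label{yang}
Theorems~\ref{main} and~\ref{class} hold for every twisted Yangian of inner type, with $(u-\zeta_j)^2$ in place of $u^{-2}+\zeta_ju^2$, for suitable $\zeta_j\in\CC$.
\end{thm}
\begin{proof}
Lemma~\ref{semi} is immediate from $\gr B=U(\fp)$. Lemma~\ref{upper} and Proposition~\ref{hull} follow from it as before.

An element of $B_{\le d}$ acts on a chain by a polynomial of total degree at most $d$ in the $u_{j,m}$. Its part of degree $d$ is the action of its symbol, through evaluation at $t=0$ on $L$ and at $t=u_{j,m}$ on the other factors. This gives Lemma~\ref{lower}, with $u$ in the role of $u^{-1}$ and with no second symbol to consider.

In Proposition~\ref{iso}, the space $\phi(A_{\le2})$ for $\bn=\mathbf 1_j$ is then spanned by $1$ and a quadratic polynomial, which we write as $(u-\zeta_j)^2$. The Grothendieck ring of $Y\g$ is commutative, so the rest of that proof is unchanged. In Proposition~\ref{fuse}, the polynomial $p$ has degree exactly one, so it has a zero.

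Finally, choose weight vectors $b_i\in B$ lifting the generators $f_i$ of $\fp$, $i\notin X$. Lifting the Chevalley--Serre relations gives a presentation of $B$ by relations of the same weights. This is all that Proposition~\ref{spin} requires.
\end{proof}

In the Hermitian case, the same presentation shows that every character of $\fk$ extends to $B$. A finite-dimensional simple module has its weights in $\chi+\sP$ for some such character $\chi$. The proof applies to these modules after replacing the trivial module by $\chi$ and measuring all weights from $\chi$.

\section{Summary and outlook}\label{sec6}
For diagonal boundaries, the irreducible representations are described by Drinfeld polynomials in the reflection-invariant variable $x$, together with a discrete label that takes $[W:W_\fk]$ values for each class of weights. No conditions link the polynomials to each other or to the label. On spin chains, the coaction axiom of the universal K-matrix~\cite{LBG,AV25} produces Sklyanin's dressed K-matrices. So Theorem~\ref{main}(ii) shows that the K-operator of every simple integral module is a subquotient of a dressed K-matrix.

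The following problems remain open.
\begin{enumerate}
\item[(1)] For the seven pairs in~\eqref{seven}, the spinorial case follows from Theorem~\ref{class} once a $(C,\lambda_{C,\xi})$-module is found for each admissible $C$. We expect these modules to exist.
\item[(2)] Outer involutions lead to twisted affine algebras. They require an analog of Lemma~\ref{upper} for non-reduced root systems.
\item[(3)] Non-diagonal boundaries, including the generalized $q$-Onsager algebras, have no weight grading of full rank. In rank one, Ito and Terwilliger reduce them to the diagonal case~\cite{IT}. A reduction in higher rank would extend the present results to these boundaries.
\item[(4)] The composition multiplicities of the chains~\eqref{chain} would determine the characters of all the simple modules classified here.
\end{enumerate}

\appendix
\section{Proof of Proposition~\ref{hull}}\label{app}
Put $N=\bM(\mu,\wt L)$ and $\ell=\mu+\epsilon\in C$. The generator $v$ of $N$ is killed by all positive root spaces of $\fp$, and by the root spaces of the $-\gamma_j$. Taking brackets, it is also killed by $\h\otimes t^2\CC[t^2]$. The set $\wt N$ is finite. So $N$ is integrable over $\fk$, and $\wt N$ is $W_\fk$-invariant.

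For a positive root $\alpha$, let $\mathrm{nc}(\alpha)$ be the sum of its coefficients on the noncompact simple roots of $C$. It is even exactly when $\alpha$ is compact. Iterated brackets of the root spaces of the $-\gamma_j$ give
\begin{equation}\label{kill}
(f_\alpha t^m)v=0\qquad\text{for }m\ge\mathrm{nc}(\alpha).
\end{equation}
Here and below, $m$ has the parity of $\mathrm{nc}(\alpha)$.

\begin{lem}\label{nil}
Let $\alpha$ be positive and let $y=f_\alpha t^m\in\fp$. If $y^nv\ne0$, then $n<\pair\ell\alpha$.
\end{lem}
\begin{proof}
Let $\beta$ be a positive compact root. If $\mu-n\beta$ is a weight of $N$, then so is its image under $s_\beta$. Therefore
\begin{equation}\label{cpt}
n\le\pair\mu\beta<\pair\ell\beta .
\end{equation}
This settles the case of compact $\alpha$. If $\mathrm{nc}(\alpha)=1$, then $n=0$ by~\eqref{kill}. We may thus assume that $\mathrm{nc}(\alpha)$ is odd and at least $3$.

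There is a root $\gamma$ with $\mathrm{nc}(\gamma)=1$ and $(\alpha,\gamma)>0$. To find it, use the reflections in the compact simple roots of $C$, which preserve $\mathrm{nc}$, to make $\alpha$ antidominant for these roots. Some noncompact simple root then pairs positively with the result, and we transport it back. Now $\beta=\alpha-\gamma$ is a positive compact root, and $(\ell,\beta)<(\ell,\alpha)$. The whole root space of $-\gamma$ kills $v$, by~\eqref{kill}. We distinguish three cases; in simply laced types all roots count as long.

Suppose that $\alpha$ is long. Then $\alpha+\gamma$ is not a root, and $(\alpha,\beta)=(\alpha,\alpha)/2$. The element $[e_\beta,y]$ has weight $-\gamma$, so it commutes with $y$ and kills $v$. Hence $e_\beta y^nv=0$, and integrability gives $(\mu-n\alpha,\beta)\ge0$. Thus
\[
n\le\frac{2(\mu,\beta)}{(\alpha,\alpha)}<\pair\ell\alpha .
\]

Suppose that $\alpha$ is short and that $\alpha+\gamma$ is not a root. Then $(f_\gamma t)^n(f_\beta t^{m-1})^nv$ is a nonzero multiple of $y^nv$. So $\mu-n\beta$ is a weight. By~\eqref{cpt} and $|\beta|\ge|\alpha|$, we get $n<\pair\ell\beta<\pair\ell\alpha$.

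Finally, suppose that $\alpha$ is short and that $\beta'=\alpha+\gamma$ is a root. Then $\g=G_2$, and $\alpha$ is the highest short root, because $\mathrm{nc}(\alpha)\ge3$. The roots $\beta$ and $\beta'$ are compact and orthogonal, so $-1\in W_\fk$. Hence $n\alpha-\mu$ is a weight. As $\alpha$ is dominant, we have $\pair{n\alpha-\mu}\alpha\le\pair\mu\alpha$, that is, $n\le\pair\mu\alpha$. Since $2\alpha=\beta+\beta'$ pairs positively with $\epsilon$, the claim follows.
\end{proof}

Let $\mathfrak n\subset\fp$ be the sum of the negative root spaces of $\fk$ and of the components of positive $t$-degree. Then $N=U(\mathfrak n)v$. We regard $\mathfrak n$ as the positive nilpotent subalgebra of $\widehat\g$. Its real roots are the pairs $a=(\alpha,m)$ with $y_a=e_\alpha t^m\in\mathfrak n$, where now $\alpha$ may have either sign. An affine weight of level $k$ with finite part $\nu$ satisfies
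\begin{equation}\label{level}
\pair{(\nu,k)}a=\pair\nu\alpha+\frac{km}{(\alpha,\alpha)} .
\end{equation}

Let $\hat\nu$ be an integral weight of positive level. The Demazure module $D(\hat\nu)$ is the $\mathfrak n$-module generated by an extremal vector of weight $\hat\nu$ in an integrable highest weight module. We use two standard facts.
\begin{enumerate}
\item[(D1)] The annihilator of the generator in $U(\mathfrak n)$ is the left ideal generated by the imaginary root spaces and by the elements $y_a^{k_a+1}$, where $k_a=\max(0,-\pair{\hat\nu}a)$. This is the Joseph--Polo--Mathieu presentation, see~\cite{Jo,Ma} and, for the affine case,~\cite{FL}.
\item[(D2)] The weights of $D(\hat\nu)$ lie in the convex hull of its extremal weights. These are obtained from $\hat\nu$ by successive reflections $\hat\eta\mapsto s_a\hat\eta$, with $a$ positive and $\pair{\hat\eta}a<0$, see~\cite{Ku}.
\end{enumerate}
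By~\eqref{level}, a reflection in (D2) moves the finite part $\eta$ to a point of the segment $[\eta,s_\alpha\eta]$. So the finite parts of all weights of $D(\hat\nu)$ lie in $\conv W\nu$.

Let $n_a$ be the largest integer with $y_a^{n_a}v\ne0$. It vanishes when $\alpha$ is positive and, by~\eqref{kill}, for all but finitely many $a$. The inequalities in Lemma~\ref{nil} are strict. Hence, for every rational $\ell'$ close enough to $\ell$ and every small rational $k>0$,
\[
n_a\le\max\big(0,-\pair{(\ell',k)}a\big)\qquad\text{for all }a .
\]
Choose $e\ge1$ such that $(e\ell',ek)$ is integral. The vector $v^{\otimes e}\in N^{\otimes e}$ is killed by $y_a^{en_a+1}$ and by the imaginary root spaces. By (D1), $U(\mathfrak n)v^{\otimes e}$ is a quotient of $D(e\ell',ek)$, with finite weights shifted by $e(\mu-\ell')$.

Let $\nu$ be a vertex of $\conv(\wt N)$. The algebra $\mathfrak n$ is generated by real root vectors, and these act nilpotently on $N$. So there is a product $g$ of exponentials of such vectors for which $gv$ has a nonzero component of weight $\nu$. Since $\nu$ is a vertex, the vector $(gv)^{\otimes e}\in U(\mathfrak n)v^{\otimes e}$ has a nonzero component of weight $e\nu$. It follows that
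\[
\nu-\mu+\ell'\in\conv W\ell'.
\]
Letting $\ell'$ tend to $\ell$ gives $\nu+\epsilon\in\conv W(\mu+\epsilon)$. This holds for all vertices, hence for all weights of $N$, and Proposition~\ref{hull} is proved.\qed

\end{document}
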